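\documentclass[reqno,11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}
\title{A new exponent for the Weyl remainder of the disk\\ and for the circle and divisor problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the remainder in the two-term Weyl law for the disk is $O(\lambda^{71/114+\eps})$ at frequency $\lambda$. We obtain the same exponent, $71/114=0.6228\ldots$, in the Gauss circle problem and for every smooth convex planar domain with positively curved boundary, and the exponent $71/228$ in the Dirichlet divisor problem. This improves the exponent $0.6289\ldots$ of Li and Yang, and passes the value $5/8$ usually regarded as the limit of the Bombieri--Iwaniec method. The proof replaces the double large sieve by maximal estimates for short exponential sums with frequencies on a cone.
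\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Setup I: Bessel zeros and the disk}

For $\nu\ge0$, let $\mathcal N_{J_\nu}(\lambda)$ and $\mathcal N_{J'_\nu}(\lambda)$ be the numbers of zeros of $J_\nu$ and $J'_\nu$ in $(0,\lambda]$, except that the origin also counts as a zero of $J_0'$. The sums
\[
\mathcal N^{\mathrm D}(\lambda):=\sum_{m\in\ZZ}\mathcal N_{J_{|m|}}(\lambda),\qquad
\mathcal N^{\mathrm N}(\lambda):=\sum_{m\in\ZZ}\mathcal N_{J'_{|m|}}(\lambda)
\]
count the Dirichlet and the Neumann eigenvalues of the unit disk up to $\lambda^2$. Put
\[
G(\nu):=\frac1\pi\left(\sqrt{\lambda^2-\nu^2}-\nu\arccos\frac\nu\lambda\right),\qquad |\nu|<\lambda .
\]
The enclosures of the Bessel phase functions due to Filonov, Levitin, Polterovich and Sher \cite[Corollaries 1.7 and 1.13]{FLPS} imply that, for $0\le\nu<\lambda$ and $E(\nu):=\lambda^{1/2}(\lambda-\nu)^{-3/2}$,
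\begin{equation}\label{eq:encl}
\begin{aligned}
\left\lfloor G(\nu)+\tfrac14-E(\nu)\right\rfloor&\le\mathcal N_{J_\nu}(\lambda)\le\left\lfloor G(\nu)+\tfrac14\right\rfloor,\\
\left\lfloor G(\nu)+\tfrac34\right\rfloor&\le\mathcal N_{J'_\nu}(\lambda)\le\left\lfloor G(\nu)+\tfrac34+E(\nu)\right\rfloor .
\end{aligned}
\end{equation}
Counting eigenvalues thus amounts to counting shifted lattice points under the graph of $G$.

\subsection{Setup II: exponential sums}\label{subs:setup}

We write $e(x):=\exp(2\pi\mathrm ix)$ and $\psi(x):=x-\lfloor x\rfloor-\frac12$. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line. A function is \emph{bounded in $C^\infty$} if it and each of its derivatives have bounds independent of the large parameters. Constants implied by $O$, $\ll$ and $\asymp$ may depend on $\eps$, on these bounds, and on the constant $c>0$ below.

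Let $\mathcal U\subset[-1/c,1/c]$ be an interval. Let $f:\mathcal U\to\RR$ be bounded in $C^\infty$, with $|f''|\ge c$. Let $W(\xi,u)$ be bounded in $C^\infty$, and vanish unless $1\le\xi\le2$ and $[u-c,u+c]\subset\mathcal U$. For $M,H,Z\ge1$ we set $T:=MH$ and
\begin{equation}\label{eq:S}
S:=\sum_{(k,l)\in\Gamma}W\left(\frac kH,\frac lk\right)e\left(Mkf\left(\frac lk\right)\right),\qquad
\Gamma:=\left\{(Zn_1,Z^{-1}n_2):n_1,n_2\in\ZZ\right\}.
\end{equation}
If $Z>1$ we also assume that $|f'''|\ge c$. This case is needed only for the divisor problem.

The contribution of frequencies of size $H$ to the lattice remainder of a curve of size $M$ is of the form $M^{1/2}H^{-3/2}S$.

\subsection{Our approach and some history}

The Gauss circle problem asks for the least $\Theta$ such that a disk of radius $M$ centred at the origin contains $\pi M^2+O(M^{\Theta+\eps})$ integer points. The conjectured value is $\frac12$, and Sierpi\'nski obtained $\frac23$. Iwaniec and Mozzochi \cite{IM} reached $\frac7{11}$ by adapting the method of Bombieri and Iwaniec \cite{BI}. Huxley \cite{Hu96,Hu03} extended their work to general curves and reached $\frac{131}{208}$. Decoupling was brought into the method by Bourgain \cite{Bo} and by Bourgain and Watt \cite{BW}. The best exponent known to us, $0.6289\ldots$, is due to Li and Yang \cite{LY}, who used the small cap decoupling theorem of \cite{GM}. Each of these exponents, halved, also holds in the divisor problem.

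The Weyl remainder of the disk has followed the same path. Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV} reduced it to a lattice count and obtained $\frac23$. The exponents of Huxley and of Li and Yang were transferred to it in \cite{GMWW} and \cite{GJWY}.

We keep two ingredients of the Bombieri--Iwaniec method: the division of the slopes $l/k$ into Farey arcs, and the simplest form of the second spacing lemma (Lemma \ref{lem:spacing}). In that method one goes on to apply a further Poisson summation on each arc, to prepare for the double large sieve. In the critical range this makes the sums longer. We omit this step, and bound the sum over an arc by the maximum of a fixed model sum over all linear phases. The model sum has few terms for its frequency resolution, and this allows us to control its large values well beyond the fourth moment.

We do so in two ways. Lemma \ref{lem:large} uses the amplitude dependent wave envelope estimate of Guth and Maldague \cite{GM}. Lemma \ref{lem:twelve} averages over one more parameter, and uses decoupling for the twisted cubic \cite{BDG}. The lowest frequencies are handled by Heath-Brown's derivative test \cite{HB}.

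The results are stated in \S\S\ref{subs:mainI}--\ref{subs:mainII} and proved in \S\ref{sec:proofs}, apart from the divisor estimate, which is proved in \S\ref{sec:divisor}. In \S\ref{sec:bench} we compare the exponents.

\subsection{Main results I: eigenvalues, lattice points and divisors}\label{subs:mainI}

From now on,
\[
\Theta:=\frac{71}{114}=0.622807\ldots
\]

\begin{theorem}\label{thm:disk}
As $\lambda\to+\infty$,
\[
\mathcal N^{\mathrm D}(\lambda)=\frac{\lambda^2}4-\frac\lambda2+O\left(\lambda^{\Theta+\eps}\right),\qquad
\mathcal N^{\mathrm N}(\lambda)=\frac{\lambda^2}4+\frac\lambda2+O\left(\lambda^{\Theta+\eps}\right).
\]
\end{theorem}

\begin{theorem}\label{thm:convex}
Let $\Omega\subset\RR^2$ be a compact convex set whose boundary is a $C^\infty$ curve of positive curvature. Then, as $M\to+\infty$,
\[
\#\left(\ZZ^2\cap M\Omega\right)=|\Omega|M^2+O\left(M^{\Theta+\eps}\right).
\]
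In particular, $\#\{(m,n)\in\ZZ^2:m^2+n^2\le x\}=\pi x+O\left(x^{71/228+\eps}\right)$.
\end{theorem}

\begin{theorem}\label{thm:divisor}
Let $d(n)$ be the number of divisors of $n$, and $\gamma_0$ be Euler's constant. Then
\[
\Delta(x):=\sum_{n\le x}d(n)-x\log x-(2\gamma_0-1)x=O\left(x^{71/228+\eps}\right).
\]
\end{theorem}

\subsection{Main results II: rounding errors and exponential sums}\label{subs:mainII}

Theorems \ref{thm:disk} and \ref{thm:convex} are consequences of the following uniform estimate.

\begin{theorem}\label{thm:round}
Let $g:[0,1]\to\RR$ be such that $g''$ is bounded in $C^\infty$ and $|g''|\ge c$. Let $w\ge0$ be bounded in $C^\infty$ and supported in $[c,1-c]$. Then, for $M\ge1$,
\[
\sum_{m\in\ZZ}w\left(\frac mM\right)\psi\left(Mg\left(\frac mM\right)\right)\ll M^{\Theta+\eps}.
\]
\end{theorem}

All these results rest on two bounds for the sum \eqref{eq:S}.

\begin{theorem}\label{thm:sums}
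Let $M^{1/4}\le H\le M^{1/2}$. Then
\begin{align}
S&\ll M^\eps\left(M^{2/15}H^{22/15}+H^2T^{-1/20}\right)&&\text{if }Z\le T^{1/6},\label{eq:first}\\
S&\ll M^\eps\left(M^{1/6}H^{4/3}+H^2T^{-1/36}\right)&&\text{if }Z\le T^{1/10}.\label{eq:second}
\end{align}
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Three known estimates}

Let $\Phi$ be a power of $4$. Let $h$ be a Schwartz function on $\RR^3$ with $\widehat h$ supported in the $\Phi^{-1}$-neighbourhood of the cone
\begin{equation}\label{eq:cone}
\left\{\xi_1^2+\xi_2^2=\xi_3^2,\ \tfrac12\le\xi_3\le1\right\}.
\end{equation}
For each dyadic $s\in[\Phi^{-1/2},1]$, divide this neighbourhood into equal sectors $\tau$ of aperture $\asymp s$, the divisions being nested. Denote the narrowest sectors by $\kappa$, let $\widehat{h_\kappa}:=\widehat h\,1_\kappa$, and put $\mathcal S_\tau:=\sum_{\kappa\subset\tau}|h_\kappa|^2$. With each $\tau$ one associates a tiling of $\RR^3$ by boxes $U$ of size $\Phi s^2\times\Phi s\times\Phi$, the wave envelopes of \cite{GWZ}. Their orientation will not matter. Let $A_U$ be the average of $\mathcal S_\tau$ over $U$, taken with the usual decaying weight adapted to $U$.

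\begin{known}[Guth--Maldague, {\cite[Theorem 2]{GM}}]\label{thm:GM}
For every $\eps>0$ there is $C_\eps$ such that, for all $V>0$ and with $y_s:=s^2V^2/(C_\eps\Phi^\eps)$,
\[
V^4\meas\{|h|>V\}\le C_\eps\Phi^\eps\sum_s\sum_\tau\sum_{U:\,A_U\ge y_s}|U|A_U^2 .
\]
\end{known}

If $A_U\ge y_s$, then $A_U^2\le4(A_U-y_s/2)_+^2$, and the right-hand side is convex in $A_U$. Jensen's inequality therefore gives the only form of the theorem that we use:
\begin{equation}\label{eq:GM}
V^4\meas\{|h|>V\}\ll\Phi^\eps\sum_s\sum_\tau\int_{\RR^3}\left(\mathcal S_\tau-\tfrac12y_s\right)_+^2 .
\end{equation}

\begin{known}[Bourgain--Demeter--Guth, \cite{BDG}]\label{thm:BDG}
Let $\zeta(w):=(w,w^2,w^3)$, and divide $[0,1]$ into intervals $\tau$ of length $1/n$. If $\widehat{h_\tau}$ is supported in the $n^{-3}$-neighbourhood of $\zeta(\tau)$ for each $\tau$, then
\[
\Big\|\sum_\tau h_\tau\Big\|_{L^{12}(\RR^3)}^2\ll n^\eps\sum_\tau\|h_\tau\|_{L^{12}(\RR^3)}^2 .
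\]
\end{known}

\begin{known}[Heath-Brown, {\cite[Theorem 1]{HB}}]\label{thm:HB}
Let $r\ge3$ and $X\ge1$. If a smooth real function $\varphi$ satisfies $|\varphi^{(r)}|\asymp TX^{-r}$ on an interval of length $O(X)$, then, summing over that interval,
\[
\sum_ne(\varphi(n))\ll X^{1+\eps}\left(\left(TX^{-r}\right)^{\frac1{r(r-1)}}+X^{-\frac1{r(r-1)}}+T^{-\frac2{r^2(r-1)}}\right).
\]
\end{known}

\subsection{Definition and properties of the model sums}\label{subs:model}

Let $1\le J\le I\le\Phi$, $N:=IJ$ and $0\le\beta\le1$. Set
\[
\Lambda:=\left\{\left(\frac{i+\beta j}I,\frac jJ\right):i,j\in\ZZ\right\},\qquad
\PP:=\Lambda\cap\left(\left[\tfrac18,2\right]\times(0,1]\right).
\]
The lattice $\Lambda$ has covolume $1/N$, its points are $1/I$-separated, and $\#\PP\ll N$. We write its points as $p=(\rho,\eta)$ and call $\eta/\rho$ the slope of $p$. For $x\in\RR^2$, $t\in\RR$ and $|a|\le\frac1{32}$, define
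\[
F(x,t,a):=\sum_{p\in\PP}e\left(x\cdot p+\frac{t\eta^2}{\rho+a\eta}\right),\qquad F^*(t,a):=\max_x|F(x,t,a)| .
\]

As a function of $x$, the sum $F$ has periods $(I,-\beta J)$ and $(0,J)$. A period cell has area $N$ and diameter $O(I)$, and all nonzero vectors of this period lattice have length at least $1$. By Bernstein's inequality, $|\nabla_xF|\le6\pi F^*$. Hence
\begin{equation}\label{eq:bern}
|F(\cdot,t,a)|\ge\tfrac12F^*(t,a)\quad\text{on a proportion $\gg1/N$ of each period cell.}
\end{equation}

\begin{lemma}\label{lem:count}
{\rm(i)} Consider disjoint intervals $\tau$ of length at most $s$, and let $n_\tau$ be the number of points of $\PP$ with slope in $\tau$. Then $n_\tau\ll Ns$, except for a family of intervals over which $\sum n_\tau^2\ll N\log2N$.

{\rm(ii)} For $\sigma>0$, let $r(d):=\#\{p\in\PP:|\det(p,d)|\le\sigma\}$. Then
\[
\sum_{d\in\Lambda,\ 0<|d|\le3}r(d)^2\ll\left(\sigma^2N^2I^2+NJ\right)\log2N .
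\]
\end{lemma}

\begin{proof}
Call a vector of $\Lambda$ oblique if its second coordinate is nonzero. There are $O(Ny^2)$ oblique vectors of length at most $y$, and none if $y<1/J$. Summing over oblique vectors with $|d|\le3$, we get
\begin{equation}\label{eq:oblique}
\sum|d|^{-2}\ll N\log2N,\qquad\sum|d|^{-3}\ll NJ .
\end{equation}
The only primitive vectors which are not oblique are $\pm(1/I,0)$.

(i) Suppose that the points counted by $n_\tau$ are not all on one ray from the origin. Their convex hull with the origin is then a lattice polygon of positive area $O(s)$, and Pick's formula gives $n_\tau\ll Ns$. Otherwise they are multiples of a primitive oblique vector $d$, and $n_\tau\le3/|d|$. Different intervals give different $d$, so \eqref{eq:oblique} applies.

(ii) Write $d=md_0$, with $d_0$ primitive and $1\le m\le3/|d_0|$. Since $\det(p,d_0)\in N^{-1}\ZZ$, this determinant takes at most $2\sigma N/m$ nonzero values on the points counted by $r(d)$. It can vanish only if $d_0$ is oblique. Each value is taken $O(1/|d_0|)$ times. Therefore
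\[
r(d)\ll\frac1{|d_0|}\left(\frac{\sigma N}m+1_{\{d_0\text{ oblique}\}}\right).
\]
It remains to square, sum over $m$, and use \eqref{eq:oblique} and $N\le I^2$.
\end{proof}

\subsection{Large values of the model sums}

In this subsection and the next, $A\ge1$ is an arbitrary constant.

\begin{lemma}\label{lem:large}
Put $\mathcal E:=N^2I^2\Phi^{-1}+NJ$. Uniformly in $|a|\le\frac1{32}$ and $V>0$,
\[
\meas\left\{|t|\le A\Phi:F^*(t,a)>V\right\}\ll\Phi^{1+\eps}\left(\frac{N^4}{V^6}+\frac{N\mathcal E}{V^4}\right).
\]
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is a power of $4$. Fix $a$ and write $z=(x,t)$. By \eqref{eq:bern} and $I\le\Phi$, it suffices to show, for any constant $A'$, that
\begin{equation}\label{eq:goal}
\meas\left\{|z|\le A'\Phi:|F(z)|>V\right\}\ll\Phi^{3+\eps}\left(\frac{N^3}{V^6}+\frac{\mathcal E}{V^4}\right).
\end{equation}

The frequencies $\xi_p=(\rho,\eta,\eta^2/(\rho+a\eta))$ have length $\asymp1$ and lie on the cone $(\xi_1+a\xi_2)\xi_3=\xi_2^2$. A linear map with bounded norm and bounded inverse takes this cone to the circular one, and the angular coordinate of $\xi_p$ is then a bi-Lipschitz function of the slope of $p$. We split $F$ into $O(1)$ subsums and treat each separately. After a bounded dilation, we may thus assume that the frequencies lie on \eqref{eq:cone}, away from its rims. We may also assume that each lies in the middle half of a sector $\kappa$: split once more into two subsums, and rotate one of them by half a sector.

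Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on a sufficiently large ball, and with $\widehat\chi$ supported in a sufficiently small ball, both centred at the origin. We apply \eqref{eq:GM} to $h(z):=\chi(z/\Phi)F(z)$. For this function,
\[
\mathcal S_\tau(z)=|\chi(z/\Phi)|^2\left(n_\tau+g_\tau(z)\right).
\]
Here $n_\tau$ is the number of frequencies in $\tau$, and $g_\tau$ is the sum of $e(z\cdot(\xi_p-\xi_{p'}))$ over the pairs $p\ne p'$ with frequencies in a common $\kappa\subset\tau$. Hence
\begin{equation}\label{eq:split}
\int\left(\mathcal S_\tau-\tfrac12y_s\right)_+^2\ll\int|\chi(z/\Phi)|^4|g_\tau|^2\,\dr z+\Phi^3n_\tau^2\,1_{\{n_\tau\gg y_s\}} .
\end{equation}

Group the terms of $g_\tau$ according to $d=p-p'\ne0$, and let $r_\tau(d)$ be the size of a group. Frequencies in different groups are $\gg1/I\ge1/\Phi$ apart, so the groups are orthogonal with respect to the weight $|\chi(z/\Phi)|^4$. Every pair that occurs satisfies $\det(p,d)\ll\Phi^{-1/2}$. Thus, for fixed $s$, we have $\sum_\tau r_\tau(d)\le r(d)$ with $\sigma\asymp\Phi^{-1/2}$. By Lemma \ref{lem:count}(ii),
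\[
\sum_\tau\int|\chi(z/\Phi)|^4|g_\tau|^2\,\dr z\ll\Phi^3\sum_d\sum_\tau r_\tau(d)^2\ll\Phi^{3+\eps}\mathcal E .
\]

For the last term of \eqref{eq:split} we use Lemma \ref{lem:count}(i). The exceptional sectors contribute $O(\Phi^{3+\eps}N)$, and $N\le\mathcal E$. The others have $n_\tau\ll Ns$, so that
\[
\sum_\tau n_\tau^2\,1_{\{n_\tau\gg y_s\}}\ll\frac1{y_s}\sum_\tau n_\tau^3\ll\frac{N^3s^2}{y_s}\ll\Phi^\eps\frac{N^3}{V^2}.
\]
Summing over the $O(\log2\Phi)$ values of $s$ proves \eqref{eq:goal}.
\end{proof}

\subsection{A twelfth moment}

The next proof uses the iteration of Pramanik and Seeger \cite{PS}, in a variable coefficient form similar to that of \cite{BHS}.

\begin{lemma}\label{lem:twelve}
We have
\[
\int_{|a|\le1/32}\int_{\Phi/A\le|t|\le A\Phi}F^*(t,a)^{12}\,\dr t\,\dr a\ll\Phi^{1+\eps}\left(N^7+N^{12}\Phi^{-5/3}\right).
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean value in $x$. By \eqref{eq:bern}, $(F^*)^{12}\ll N\langle|F|^{12}\rangle$. Fix a small $\delta>0$, assume that $\Phi$ is large, and let $L\asymp\Phi^\delta$ be the fourth power of an integer. A loss of $L^{O(1)}$, with an absolute exponent, is acceptable.

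Divide the range of $a$ into $O(L)$ intervals of length at most $1/L$. On the interval centred at $a_0$, replace $\rho$ by $\rho+a_0\eta$ and $a$ by $a-a_0$. Next divide $\PP$ into $O(L)$ parts, on each of which $\rho$ varies by at most $1/L$ and the slope by at most $1$. Rescale each part, and $t$, by a bounded factor. These operations change slopes in a bi-Lipschitz way, so Lemma \ref{lem:count}(i) remains applicable. We are left with a sum of terms $e(\rho\,\varphi(u))$, where $u$ is the slope and
\[
\rho=1+O(1/L),\qquad\varphi(u):=x_1+x_2u+\frac{tu^2}{1+au}.
\]
For an interval $\tau$, let $F_\tau$ be the subsum with $u\in\tau$. Put
\[
\mathcal D_A:=\{\Phi/A\le|t|\le A\Phi,\ |a|\le A/L\},\qquad
\|F_\tau\|_A^{12}:=\frac1\Phi\iint_{\mathcal D_A}\left\langle|F_\tau|^{12}\right\rangle\dr t\,\dr a .
\]
We claim that if $\tau=[u_0,u_0+\sigma)$, with $L\Phi^{-1/3}\le\sigma\le1$, is divided into intervals $\tau'$ of length $\sigma L^{-1/4}$, then
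\begin{equation}\label{eq:step}
\|F_\tau\|_A^2\ll_{A,\delta}L^\delta\sum_{\tau'}\|F_{\tau'}\|_{4A}^2+\Phi^{-10}.
\end{equation}

To prove this, replace $(x,t,a)$ by the coordinates $y_r:=\varphi^{(r)}(u_0)/r!$, $0\le r\le3$. We have
\[
y_2=\frac t{(1+au_0)^3},\qquad y_3=-\frac{ta}{(1+au_0)^4},\qquad\dr y_2\,\dr y_3\asymp\Phi\,\dr t\,\dr a .
\]
The mean in $x$ equals the mean in $(y_0,y_1)$, and
\[
\varphi(u_0+v)=y_0+y_1v+y_2v^2+y_3v^3+\frac{y_3^2v^4}{y_2-y_3v}.
\]
Take $y$ with $(t,a)\in\mathcal D_{2A}$. For $z\in\RR^3$ with $|z|\le L$, let
\[
y^z:=y+\left(0,z_1\sigma^{-1},z_2\sigma^{-2},z_3\sigma^{-3}\right).
\]
This shift changes $y_2$ and $y_3$ by at most $\Phi/L^2$. It therefore maps $\mathcal D_{2A}$ into $\mathcal D_{4A}$, and its inverse maps $\mathcal D_A$ into $\mathcal D_{2A}$.

Write $u=u_0+\sigma w$ and $X_r:=\sigma^ry_r+z_r$. Up to a term independent of $z$, the phase $\rho\,\varphi(u)$ at $y^z$ equals
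\[
z\cdot\zeta(w)+\left[(\rho-1)\,z\cdot\zeta(w)+\frac{\rho X_3^2w^4}{X_2-X_3w}\right].
\]
Here $|X_2|\asymp\Phi\sigma^2\ge L^2$ and $|X_3|\ll|X_2|/L$. Hence the $z$-derivatives of order $r\ge1$ of the bracket are $O(L^{-r})$.

Fix a nonzero smooth $\chi$ supported in the unit ball. Each term of $\chi(z/L)F_{\tau'}(y^z)$ has the form $e(z\cdot\zeta(w))\,b(z/L)$, with $b$ bounded in $C^\infty$ and supported in the unit ball. Cutting off its Fourier transform outside the ball of radius $L^{-3/4}$ about $\zeta(w)$ changes it by $O(\Phi^{-100})$ in $L^{12}$. There are $O(\Phi^2)$ terms, so Theorem \ref{thm:BDG} with $n=L^{1/4}$ gives
\[
\left\|\chi(z/L)F_\tau(y^z)\right\|_{L^{12}(\dr z)}^2\ll L^\delta\sum_{\tau'}\left\|\chi(z/L)F_{\tau'}(y^z)\right\|_{L^{12}(\dr z)}^2+\Phi^{-20}.
\]
We take $L^6$ norms in $y$, using the mean in $(y_0,y_1)$ and the measure $\Phi^{-2}\dr y_2\,\dr y_3$ on $\mathcal D_{2A}$. Minkowski's inequality and translation invariance give \eqref{eq:step}.

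After $O(1/\delta)$ applications of \eqref{eq:step}, which cost $O_\delta(L^{O(1)})$ in total, we reach intervals $\tau$ of length at most $L\Phi^{-1/3}$. If $F_\tau$ has $n_\tau$ terms, then $|F_\tau|\le n_\tau$ and $\langle|F_\tau|^2\rangle=n_\tau$, so its squared norm is $O(n_\tau^{11/6})$. By Lemma \ref{lem:count}(i),
\[
\sum_\tau n_\tau^{11/6}\ll N\left(NL\Phi^{-1/3}\right)^{5/6}+N\log2N .
\]
Raising this to the sixth power and multiplying by $N\Phi$ proves the lemma.
\end{proof}

\subsection{The Farey dissection}

We now assume that $M$ is large, $M^{1/4}\le H\le M^{1/2}$, and $Z\le T^{1/6}$. Put
\[
R:=T^{1/5},\qquad K:=H/R,\qquad\text{so that}\quad1\le K\le R^{2/3}.
\]
Distinct primitive vectors $(q,b)\in\Gamma$ with $0<q\le Q$ have slopes $b/q$ at least $Q^{-2}$ apart. Thus $O(Q^2)$ of them have slope in $\mathcal U$.

For $Q=R$ these slopes are, up to the factor $Z^{-2}$, the Farey fractions of order $R/Z$. They divide the line into open \emph{arcs}. The vectors $v=(q,b)$ and $v'=(q',b')$ at the ends of an arc form a basis of $\Gamma$, and $q+q'>R$. We label them so that $q<q'$. Then $q'>R/2$, and the arc has length $1/(qq')\le2/R$. By the symmetry $l\mapsto-l$, we need only consider arcs with $\det(v,v')=1$.

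Let $S_\omega$ be the part of $S$ with $l/k$ in the arc $\omega$. It runs over positive integer combinations of $v$ and $v'$, and so has $O(H^2/(qR))$ terms. The arcs with $q\le R^{2/3}$, and the points with slope at an end of an arc, therefore contribute
\begin{equation}\label{eq:trivial}
O\left(H^2R^{-1/3}+HR\right)
\end{equation}
to $S$.

For a remaining arc, write $v'=nv+v''$, where $n\in\ZZ$ and the first coordinate of $v''$ is $\alpha q$ with $0\le\alpha<1$. Put $s:=b/q$. We sort the arcs which meet the support of the sum into $O(\log M)$ families $\mathcal A$. In each family,
\[
Q/2<q\le Q,\qquad|\alpha-\beta|\le\tfrac1{64},
\]
with fixed $Q\in[R^{2/3},R]$ and $\beta\in[0,1]$. Thus $\#\mathcal A\ll Q^2$. We use the model sum of \S\ref{subs:model} with this $\beta$ and with
\begin{equation}\label{eq:params}
Y:=R/Q,\qquad I:=4KY,\qquad J:=4K,\qquad\Phi:=RY^2=QY^3 .
\end{equation}
To each $\omega\in\mathcal A$ we attach the numbers
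\[
t_\omega:=\frac{MJ^2f''(s)}{2Iq^3},\qquad a_\omega:=\frac{\alpha-\beta}Y,
\]
and the cell
\[
\mathcal C_\omega:=\left\{(t,a):|t-t_\omega|\le1,\ |a-a_\omega|\le1/\Phi\right\}.
\]
On every cell, $|t|\asymp\Phi$ and $|a|\le1/(32Y)$.

\begin{lemma}\label{lem:local}
For all $(t,a)\in\mathcal C_\omega$ we have $S_\omega\ll F^*(t,a)\log M$.
\end{lemma}

\begin{proof}
Write $(k,l)=iv+jv''$. Let $p=(\rho,\eta)$ be the point of $\Lambda$ with the same $i,j$, and put $\rho':=\rho+a_\omega\eta$. Then
\[
k=qI\rho',\qquad\frac lk=s+\frac j{qk}=s+\frac J{q^2I}\,\frac\eta{\rho'} .
\]
The slope lies in $\omega$ exactly when $j\ge1$ and $i-nj\ge1$. If also $H\le k\le2H$, then $j<k/q'<J$ and $\frac14\le\rho'\le1$. Hence $p\in\PP$, and moreover $i-nj\le2H$.

By Taylor's formula,
\[
Mkf\left(\frac lk\right)=Mf(s)k+\frac{Mf'(s)}qj+\frac{t_\omega\eta^2}{\rho+a_\omega\eta}+\mathcal R(p).
\]
The first two terms are linear in $p$. On a neighbourhood of $[\frac18,2]\times[0,1]$, the remainder $\mathcal R$ and each of its derivatives are
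\[
O\left(T(RQ)^{-3}\right)=O\left(R^2Q^{-3}\right)=O(1).
\]
Replacing $(t_\omega,a_\omega)$ by $(t,a)$ also changes the phase by a function bounded in $C^\infty$. Therefore
\[
S_\omega=\sum_{p\in\PP}1_{\{1\le i-nj\le2H\}}\,B(p)\,e\left(x_0\cdot p+\frac{t\eta^2}{\rho+a\eta}\right),
\]
where $x_0\in\RR^2$, and $B$ is bounded in $C^\infty$ with bounded support. By Fourier inversion, $B$ is a superposition of the functions $e(x\cdot p)$ of total mass $O(1)$. The integer $i-nj$ is linear in $p$, so the indicator is such a superposition of total mass $O(\log M)$, by the $L^1$ bound for the Dirichlet kernel.
\end{proof}

The next lemma and its proof are essentially those of \cite{BI,IM}; see also \cite{Hu96}.

\begin{lemma}\label{lem:spacing}
If $Z^2\le R$, there are $O(Q^2)$ pairs $\omega,\tilde\omega\in\mathcal A$ whose cells intersect.
\end{lemma}

\begin{proof}
For such a pair, $|\tilde\alpha-\alpha|\le2Y/\Phi\le2/Q$ and $t_{\tilde\omega}/t_\omega=1+O(1/\Phi)$. Let $\gamma$ be the matrix taking $v,v''$ to $\tilde v,\tilde v''$. It has determinant one and preserves $\Gamma$, so $\gamma_{11}$, $\gamma_{22}$, $Z^{-2}\gamma_{12}$ and $Z^2\gamma_{21}$ are integers. The pair is determined by $\gamma$ and $s$. Direct calculation gives
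\[
\gamma_{12}=q\tilde q(\tilde\alpha-\alpha)\ll Q,\qquad\gamma_{11}+\gamma_{12}s=\frac{\tilde q}q,\qquad\gamma_{22}-\gamma_{12}\tilde s=\frac q{\tilde q}.
\]
In particular $\gamma_{11},\gamma_{22}\ll1+|\gamma_{12}|$. The condition on $t_{\tilde\omega}/t_\omega$ reads
\begin{equation}\label{eq:coinc}
\log\frac{f''(\tilde s)}{f''(s)}-3\log(\gamma_{11}+\gamma_{12}s)\ll\frac1\Phi,\qquad\text{where}\quad\tilde s=\frac{\gamma_{21}+\gamma_{22}s}{\gamma_{11}+\gamma_{12}s}.
\end{equation}

If $\gamma_{12}=0$, then $\gamma_{11}=\gamma_{22}=1$ and $\tilde s=s+\gamma_{21}$. For $Z=1$ this leaves $O(1)$ matrices. The same is true for $Z>1$, since \eqref{eq:coinc} and $|f'''|\ge c$ give $\gamma_{21}\ll1/\Phi\le Z^{-2}$.

If $\gamma_{12}=mZ^2\ne0$, then $\gamma_{11}\gamma_{22}\equiv1\pmod m$. There are $O(|\gamma_{12}|)$ choices for $\gamma_{11}$, then $O(Z^2)$ for $\gamma_{22}$, and these determine $\gamma_{21}$.

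It follows that for any constant $C$ there are $O(1)$ matrices with $|\gamma_{12}|\le C$, and they account for $O(Q^2)$ pairs. Suppose that $|\gamma_{12}|>C$, with $C$ large. The real $s\in\mathcal U$ with $\gamma_{11}+\gamma_{12}s\in[\frac12,2]$ and $\tilde s\in\mathcal U$ form an interval. On it, the derivative of the left-hand side of \eqref{eq:coinc} has modulus at least $\frac32|\gamma_{12}|-O(1)\ge|\gamma_{12}|$. Since $\Phi\ge Q$, the slope $s$ is confined to an interval of length $O(1/(Q|\gamma_{12}|))$, which leaves $O(Q/|\gamma_{12}|)$ choices. Each of the $O(Q/Z^2)$ nonzero values of $m$ thus gives $O(QZ^2)$ pairs.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sums}}

Fix a family $\mathcal A$. By \eqref{eq:params}, $N\asymp K^2Y$ and $\mathcal E\asymp K^6Y^2/R+K^3Y$. Put
\[
V_0:=\left(N^4Y^5\right)^{1/6}+\left(N\mathcal EY^5\right)^{1/4}\asymp K^{4/3}Y^{3/2}+K^2R^{-1/4}Y^2+K^{5/4}Y^{7/4}.
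\]
Then
\begin{equation}\label{eq:V0}
Q^2V_0\ll R^2\left(K^{4/3}+K^2R^{-1/4}\right)=M^{2/15}H^{22/15}+H^2T^{-1/20}.
\end{equation}
For $V\ge V_0$, the measure in Lemma \ref{lem:large} is $O(\Phi^{1+\eps}Y^{-5}(V_0/V)^4)$. Hence, for each $a$,
\begin{equation}\label{eq:tail}
\int_{|t|\ll\Phi}(F^*-V_0)_+^r\,\dr t\ll\Phi^{1+\eps}Y^{-5}V_0^r,\qquad r=1,2 .
\end{equation}

\begin{description}
\item[Case $Z\le T^{1/10}$.] Here $Z^2\le R$. Let $\mu:=\sum_{\omega\in\mathcal A}1_{\mathcal C_\omega}$. This function is integer-valued, and each cell has area $4/\Phi$. Lemmas \ref{lem:local} and \ref{lem:spacing} give
\[
\sum_{\omega\in\mathcal A}|S_\omega|\ll M^\eps\Phi\iint\mu F^*,\qquad\iint\mu^r\ll\frac{Q^2}\Phi\quad(1\le r\le2).
\]
We use $F^*\le V_0+(F^*-V_0)_+$, the Cauchy--Schwarz inequality, and \eqref{eq:tail}. Since $|a|\le1/Y$ on the cells and $\Phi=QY^3$,
\[
\Phi\iint\mu F^*\ll Q^2V_0+\Phi^{1+\eps}\left(\frac{Q^2}\Phi\right)^{1/2}\left(\frac{\Phi V_0^2}{Y^6}\right)^{1/2}\ll M^\eps Q^2V_0 .
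\]
Alternatively, H\"older's inequality and Lemma \ref{lem:twelve} give
\begin{align*}
\Phi\iint\mu F^*&\ll M^\eps Q^2Y^{1/2}\left(N^7+N^{12}\Phi^{-5/3}\right)^{1/12}\\
&\ll M^\eps Q^2\left(K^{7/6}Y^{13/12}+K^2R^{-5/36}Y^{11/9}\right)\\
&\ll M^\eps R^2\left(K^{7/6}+K^2R^{-5/36}\right)=M^\eps\left(M^{1/6}H^{4/3}+H^2T^{-1/36}\right).
\end{align*}

\item[Case $T^{1/10}<Z\le T^{1/6}$.] Group the arcs according to $s$ modulo $Z^{-2}$. There are $O(Q^2/Z^2)$ groups, each with $O(Z^2)$ arcs. Within a group, the vectors $v$ differ by shears preserving $\Gamma$, so $q$, $\alpha$ and $a_\omega$ are constant. Since $|f'''|\ge c$, the numbers $t_\omega$ are $\gg\Phi/Z^2$ apart. By Lemma \ref{lem:local} and \eqref{eq:tail}, a group contributes
\[
\ll M^\eps\left(Z^2V_0+\left(1+\frac{Z^2}\Phi\right)\frac{\Phi V_0}{Y^5}\right)\ll M^\eps Z^2V_0,
\]
because $\Phi=RY^2\le Z^2Y^2$. The family again contributes $O(M^\eps Q^2V_0)$.
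\end{description}

We sum over the families and use \eqref{eq:V0}. The terms \eqref{eq:trivial} are dominated by both of the asserted bounds. This proves \eqref{eq:first} and \eqref{eq:second}.\qed

\subsection{Proof of Theorem \ref{thm:round}}\label{subs:round}

Subtracting from $Mg(m/M)$ a linear function of $m$ with integer coefficients, we may assume that $g$ itself is bounded in $C^\infty$. Put $\delta:=M^{\Theta-1}$. Let $\chi$ be an even smooth probability density supported in $[-1,1]$, and set
\[
\psi_\delta(y):=\int\psi(y-\delta v)\chi(v)\,\dr v=-\sum_{k\ge1}\widehat\chi(k\delta)\frac{\sin2\pi ky}{\pi k}.
\]
Since $\psi(y)-y$ is non-increasing,
\[
\psi_\delta(y+\delta)-\delta\le\psi(y)\le\psi_\delta(y-\delta)+\delta .
\]
As $w\ge0$, we may replace $\psi$ by $\psi_\delta$ at a cost $O(M\delta)=O(M^\Theta)$, absorbing the shifts $\pm\delta$ into $g$. The terms with $k>M^{1-\Theta+\eps}$ are negligible.

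For $u\in\mathcal U:=g'([0,1])$, define $x_u$ by $g'(x_u)=u$, and put $f(u):=g(x_u)-ux_u$. Then $f''(u)=-1/g''(x_u)$. Poisson summation and stationary phase give
\[
\sum_mw\left(\frac mM\right)e\left(kMg\left(\frac mM\right)\right)=\left(\frac Mk\right)^{1/2}\sum_lw_1\left(\frac lk\right)e\left(Mkf\left(\frac lk\right)\right)+O\left((Mk)^{-1/2}\right),
\]
where $w_1(u):=e(\pm\frac18)\,w(x_u)|g''(x_u)|^{-1/2}$. After a smooth partition of unity in $k$, it remains to prove that
\begin{equation}\label{eq:need}
M^{1/2}H^{-3/2}|S|\ll M^{\Theta+\eps}\qquad\text{for }H=M^h,\quad0\le h\le\tfrac{43}{114}+\eps,
\end{equation}
where $S$ is a sum \eqref{eq:S} with $Z=1$.

For small $h$ we use Theorem \ref{thm:HB}. The function $\phi(k,l):=kf(l/k)$ is homogeneous of degree one. By Euler's identity, at $P=(k,l)$,
\[
D^6\phi(P)[P,P,P,P,e_2,e_2]=24f''(l/k)/k,\qquad e_2:=(0,1).
\]
Thus the sextic form $v\mapsto\partial_v^6\phi(P)$ has norm $\asymp H^{-5}$ on the support of the sum. Its value has the same order at one of the seven vectors $v=(n,1)$, $0\le n\le6$. Divide the support into $O(1)$ convex pieces, on each of which a single $v$ works. Sum along the $O(H)$ lattice lines parallel to $v$, removing $W$ by partial summation. Theorem \ref{thm:HB} with $r=6$ and $X=H$ gives
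\begin{equation}\label{eq:third}
S\ll H^{2+\eps}\left(\left(TH^{-6}\right)^{1/30}+H^{-1/30}+T^{-1/90}\right).
\end{equation}

The following table lists the exponents of $M$ which our three estimates give for the left-hand side of \eqref{eq:need}.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{@{}ccll@{}}
\toprule
\text{range of }h&\text{estimate}&\text{exponents}&\text{their maxima on the range}\\
\midrule
\left[0,\frac5{19}\right]&\eqref{eq:third}&\frac8{15}+\frac h3,\quad\frac12+\frac{7h}{15},\quad\frac{22}{45}(1+h)&0.6210\ldots,\quad\frac{71}{114},\quad0.6175\ldots\\
\left[\frac5{19},\frac6{19}\right]&\eqref{eq:second}&\frac23-\frac h6,\quad\frac{17}{36}(1+h)&\frac{71}{114},\quad0.6213\ldots\\
\left[\frac6{19},\frac{43}{114}\right]&\eqref{eq:first}&\frac{19}{30}-\frac h{30},\quad\frac9{20}(1+h)&\frac{71}{114},\quad0.6197\ldots\\
\bottomrule
\end{array}
\]
None exceeds $\Theta$, and \eqref{eq:need} follows.\qed

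\subsection{Proof of Theorem \ref{thm:convex}}

By a partition of unity, it suffices to count lattice points with a weight $\chi(m/M,n/M)$, where $\chi\ge0$ is smooth and has small support. If the support lies inside $\Omega$, Poisson summation gives $M^2\int\chi+O(1)$. Otherwise, after a symmetry of $\ZZ^2$, the set $\Omega$ is given near the support by $y\le g(x)$, with $g''\ne0$. Put $x=m/M$. By the Euler--Maclaurin formula,
\[
\sum_{n\le Mg(x)}\chi\left(x,\frac nM\right)=M\int_{-\infty}^{g(x)}\chi(x,y)\,\dr y-\chi(x,g(x))\,\psi(Mg(x))+O\left(M^{-1}\right).
\]
We sum over $m$. The first term gives $M^2\int_\Omega\chi+O(1)$. The second gives $O(M^{\Theta+\eps})$ by Theorem \ref{thm:round}, after an integer translation of $m$ and a bounded rescaling of $M$.\qed

\subsection{Proof of Theorem \ref{thm:disk}}

Let $n_m$ be the $m$th term of $\mathcal N^{\mathrm D}(\lambda)$ or $\mathcal N^{\mathrm N}(\lambda)$, and let $b=\frac14$ or $b=\frac34$, respectively. Then $n_m=0$ for $|m|\ge\lambda$. The function $G(|\nu|)$, extended by zero, has integral $\lambda^2/4$, and its derivative has total variation $O(1)$. Therefore
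\[
\sum_{|m|<\lambda}\left(G(|m|)+b-\tfrac12\right)=\frac{\lambda^2}4+(2b-1)\lambda+O(1).
\]
It remains to bound the sum over $|m|<\lambda$ of
\[
r_m:=n_m-G(|m|)-b+\tfrac12 .
\]
We take a smooth non-negative partition of unity on $(-\lambda,\lambda)$ with three kinds of pieces.

\begin{description}
\item[The edges $\lambda-|m|\ll\lambda^{1/3}$.] Here $G(|m|)\ll1$. The Dirichlet upper bound in \eqref{eq:encl} gives $n_m\ll1$, and the same follows in the Neumann case by interlacing. The contribution is $O(\lambda^{1/3})$.

\item[The pieces $\lambda-|m|\asymp D$.] Here $D$ is dyadic, $\lambda^{1/3}\le D\le\lambda/8$, and by symmetry $m>0$. Put $M:=D^{3/2}\lambda^{-1/2}$, so that $1\le M\le D$. Since $G''(\nu)=\frac1\pi(\lambda^2-\nu^2)^{-1/2}$, on this piece
\[
G''\asymp MD^{-2},\qquad G^{(r)}\ll MD^{-r}\quad(r\ge2),\qquad E\le C/M
\]
for some constant $C$. By \eqref{eq:encl},
\begin{equation}\label{eq:squeeze}
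-\psi\left(G(m)+b-\frac CM\right)-\frac CM\le r_m\le-\psi\left(G(m)+b+\frac CM\right)+\frac CM .
\end{equation}
Split the sum into residue classes $m=qm'+m_0$ modulo $q:=\lceil D/M\rceil$. In the variable $m'$, the piece has length $\asymp M$, the second derivative of $G$ is $\asymp M^{-1}$, and the $r$th is $O(M^{1-r})$. Theorem \ref{thm:round} therefore applies to each class and to both sides of \eqref{eq:squeeze}, uniformly in $D$. Since $\Theta>\frac13$, the contribution is
\[
\ll qM^{\Theta+\eps}\ll\lambda^{\Theta+\eps}(D/\lambda)^{(3\Theta-1)/2}\le\lambda^{\Theta+\eps}.
\]

\item[The central piece $\lambda-|m|\gg\lambda$.] The identity $G(-\nu)=G(\nu)+\nu$ shows that $G(|m|)-G(m)$ is an integer. Hence \eqref{eq:squeeze} holds for both signs of $m$, with $M=\lambda$. The function $G$ is smooth across the origin, and Theorem \ref{thm:round} gives $O(\lambda^{\Theta+\eps})$.
\end{description}

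Summing the $O(\log\lambda)$ contributions completes the proof.\qed

\section{The divisor problem}\label{sec:divisor}

\subsection{Setup III}

Put $M:=x^{1/2}$. For $1\le X\le x$, the truncated Vorono\"\i\ formula \cite[\S12.4]{Ti} states that
\[
\Delta(x)=\frac{M^{1/2}}{\pi\sqrt2}\sum_{n_1n_2\le X}\frac{\cos\left(4\pi M\sqrt{n_1n_2}-\frac\pi4\right)}{(n_1n_2)^{3/4}}+O\left(M^{1+\eps}X^{-1/2}\right).
\]
We average it over $X\asymp M^{2-2\Theta}$ with a smooth weight. This makes the cutoff smooth, and the error is $O(M^{\Theta+\eps})$.

Use a smooth partition of unity to localise to $n_2/n_1\asymp Z^2$ and $Zn_1\in[H,2H]$. By symmetry we may take $Z\ge1$. With $(k,l)=(Zn_1,n_2/Z)$, we obtain $O(\log^2M)$ expressions $M^{1/2}H^{-3/2}S$. Here $S$ is a sum \eqref{eq:S} with
\[
f(u)=2\sqrt u,\qquad u\asymp1,\qquad Z\ll H\ll M^{43/114}.
\]
It suffices to prove \eqref{eq:need} for these sums.

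\subsection{Proof of Theorem \ref{thm:divisor}}

There are $O(H/Z)$ values of $n_1$. The $r$th derivative of the phase in $n_2$ has modulus $\asymp T(HZ)^{-r}$. For every $r\ge3$, Theorem \ref{thm:HB} therefore gives
\begin{equation}\label{eq:HBZ}
S\ll M^\eps H^2\left(\left(T(HZ)^{-r}\right)^{\frac1{r(r-1)}}+(HZ)^{-\frac1{r(r-1)}}+T^{-\frac2{r^2(r-1)}}\right).
\end{equation}

\begin{description}
\item[Case $Z\le T^{1/10}$.] For $r=6$, \eqref{eq:HBZ} implies \eqref{eq:third}. Both parts of Theorem \ref{thm:sums} apply, and the table in \S\ref{subs:round} proves \eqref{eq:need}.

\item[Case $T^{1/10}<Z\le T^{1/6}$.] For $h\ge\frac6{19}$ we use \eqref{eq:first} as before. For $h\le\frac6{19}$ we take $r=4$ in \eqref{eq:HBZ}. The resulting exponents in \eqref{eq:need} are at most
\[
\frac{33+13h}{60},\qquad\frac{59+49h}{120},\qquad\frac{11(1+h)}{24},
\]
and all are less than $0.621$.

\item[Case $Z>T^{1/6}$.] We take $r=3$. The exponents are at most
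\[
\frac{7+h}{12},\qquad\frac{17+11h}{36},\qquad\frac{7(1+h)}{18},
\]
and all are less than $0.615$ for $h\le\frac{43}{114}$.
\end{description}

Hence $\Delta(x)\ll M^{\Theta+\eps}\ll x^{71/228+\eps}$.\qed

\section{Benchmarking and conclusions}\label{sec:bench}

The table compares our exponents with earlier ones, rounded to five decimal places.
\begin{center}
\begin{tabular}{@{}lcc@{}}
\toprule
&circle problem (power of the radius)&divisor problem\\
\midrule
Sierpi\'nski, Vorono\"\i&$0.66667$&$0.33333$\\
Iwaniec--Mozzochi \cite{IM}&$0.63636$&$0.31818$\\
Huxley \cite{Hu03}&$0.62981$&$0.31490$\\
Li--Yang \cite{LY}&$0.62897$&$0.31448$\\
Theorems \ref{thm:convex} and \ref{thm:divisor}&$0.62281$&$0.31140$\\
conjectured&$0.5$&$0.25$\\
\bottomrule
\end{tabular}
\end{center}

In the circle problem, the estimate \eqref{eq:first} together with the trivial bound for $H\le M^{1/4}$ already gives the exponent $\frac58$. The further gain comes from \eqref{eq:second} and \eqref{eq:third}. The value $\frac{71}{114}$ is attained at the intermediate frequencies $H=M^{5/19}$ and $H=M^{6/19}$, while the highest frequencies alone would allow $\frac{18}{29}=0.6206\ldots$. The conjectured exponent $\frac12$ remains open.

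\begin{thebibliography}{GMWW21}
\small
\bibitem[BHS20]{BHS} D. Beltran, J. Hickman, and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020), 403--433.

\bibitem[BI86]{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.

\bibitem[Bo17]{Bo} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. \textbf{30} (2017), 205--224.

\bibitem[BDG16]{BDG} J. Bourgain, C. Demeter, and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem[BW17]{BW} J. Bourgain and N. Watt, \emph{Mean square of zeta function, circle problem and divisor problem revisited}, arXiv:1709.04340 (withdrawn).

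\bibitem[CdV11]{CdV} Y. Colin de Verdi\`ere, \emph{On the remainder in the Weyl formula for the Euclidean disk}, S\'emin. Th\'eor. Spectr. G\'eom. \textbf{29} (2010--2011), 1--13.

\bibitem[FLPS24]{FLPS} N. Filonov, M. Levitin, I. Polterovich, and D. A. Sher, \emph{Uniform enclosures for the phase and zeros of Bessel functions and their derivatives}, SIAM J. Math. Anal. \textbf{56} (2024); arXiv:2402.06956v3.

\bibitem[GJWY26]{GJWY} J. Guo, T. Jiang, Z. Wang, and X. Yang, \emph{Bessel functions and Weyl's law for balls and spherical shells}, Adv. Math. \textbf{484} (2026), 110715.

\bibitem[GMWW21]{GMWW} J. Guo, W. M\"uller, W. Wang, and Z. Wang, \emph{The Weyl formula for planar annuli}, J. Funct. Anal. \textbf{281} (2021), 109063.

\bibitem[GM22]{GM} L. Guth and D. Maldague, \emph{Amplitude dependent wave envelope estimates for the cone in $\RR^3$}, arXiv:2206.01093.

\bibitem[GWZ20]{GWZ} L. Guth, H. Wang, and R. Zhang, \emph{A sharp square function estimate for the cone in $\RR^3$}, Ann. of Math. (2) \textbf{192} (2020), 551--581.

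\bibitem[HB17]{HB} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 88--103.

\bibitem[Hu96]{Hu96} M. N. Huxley, \emph{Area, lattice points, and exponential sums}, Oxford University Press, 1996.

\bibitem[Hu03]{Hu03} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) \textbf{87} (2003), 591--609.

\bibitem[IM88]{IM} H. Iwaniec and C. J. Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory \textbf{29} (1988), 60--93.

\bibitem[KF65]{KF} N. V. Kuznetsov and B. V. Fedosov, \emph{An asymptotic formula for eigenvalues of a circular membrane}, Differ. Uravn. \textbf{1} (1965), 1682--1685.

\bibitem[LY23]{LY} X. Li and X. Yang, \emph{An improvement on Gauss's circle problem and Dirichlet's divisor problem}, arXiv:2308.14859.

\bibitem[PS07]{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

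\bibitem[Ti86]{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.
\end{thebibliography}

\end{document}
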